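\documentclass[runningheads]{llncs}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}

\title{A Polynomial Improvement of the Moore Bound for Unbalanced Bipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{A Polynomial Improvement of the Moore Bound}
\institute{}

\maketitle

\begin{abstract}
Let $\ex(m,n,\cC_{2k})$ be the largest number of edges in a bipartite graph
with parts of sizes $m\leq n$ and no cycle of length at most $2k$. For odd $k$
and $n\leq m^{(k+1)/(k-1)}$, the Moore bound gives
$$
    \ex(m,n,\cC_{2k})=O\bigl((mn)^{(k+1)/(2k)}\bigr).
$$
The girth problem for bipartite graphs asks whether this is the true order of
magnitude. We show that in general it is not. For every odd $k\geq5$ there is
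an interval of values of $\log n/\log m$ on which the Moore bound is too large
by a power of $m$. For example,
$$
    \ex(m,n,\cC_{10})=O\bigl(m^{96/161}n^{97/161}\bigr)
    \qquad\text{for } m^{10/7}\leq n\leq m^{3/2}.
$$
For the hexagon ($k=3$), we show that a biregular graph needs asymptotically
twice as many vertices as the Moore bound requires, once its degrees are large
and far outside the range allowed by Higman's inequality.
\end{abstract}

\section{Introduction}

Given a family $\mathcal F$ of graphs, let $\ex(n,\mathcal F)$ denote the
largest size of an $\mathcal F$-free graph on $n$ vertices, and let
$\ex(m,n,\mathcal F)$ denote the largest size of an $\mathcal F$-free bipartite
graph with parts of sizes $m\leq n$. We write
$\cC_{2k}=\{C_4,C_6,\ldots,C_{2k}\}$. The theorem of Bondy and
Simonovits~\cite{BS} states that $\ex(n,C_{2k})=O(n^{1+1/k})$. Much later work
concerns the implied constant. For the hexagon, see F\"uredi, Naor, and
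Verstra\"ete~\cite{FNV} and the recent paper of Das, Islam, Mohapatra, and
Sen~\cite{DIMS}, both of which use estimates for $\ex(m,n,C_6)$. The exponent in
all of these bounds comes from comparing the number of paths of length $k$ with
the number of pairs of vertices. The main question of the subject is whether
this comparison gives the right exponent.

Let $k=2\ell+1$ be odd. If a bipartite graph of girth greater than $2k$ has
parts $X$ and $Y$ with average degrees $d_X,d_Y\geq2$, then counting paths gives
the \emph{Moore bound}
\begin{equation}\label{eq:moore}
    |X|\geq(d_X-1)^{\ell}(d_Y-1)^{\ell+1};
\end{equation}
see Hoory~\cite{Hoory}, and de Caen and Sz\'ekely~\cite{dCS} for earlier work on
$k=3$. Naor and Verstra\"ete~\cite{NV} proved the corresponding estimate for a
single forbidden cycle, so that
\begin{equation}\label{eq:NV}
    \ex(m,n,\cC_{2k})\leq\ex(m,n,C_{2k})
    \leq(2k-3)\Bigl((mn)^{\frac{k+1}{2k}}+m+n\Bigr).
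\end{equation}
The first term is the largest when $n\leq m^{(k+1)/(k-1)}$.

There are two kinds of evidence that this exponent might be correct. First,
generalized polygons attain it for $k=3$ when $\log n/\log m\in\{1,8/7,5/4\}$,
for $k=5$ when $\log n/\log m\in\{1,11/9\}$, and for $k=7$ when
$\log n/\log m=11/10$. Second, it is correct for a slightly relaxed problem.
Extending a construction of Conlon~\cite{Conlon},
Theodorakopoulos~\cite{Theo} showed that if each pair of vertices may be joined
by a bounded number of paths of length $k$, then the order
$(mn)^{(k+1)/(2k)}$ is attained for every odd $k\geq3$ and every rational value
of $\log n/\log m$ in $(1,\frac{k+1}{k-1}]$.

The known obstructions do not affect the exponent. Feit and Higman~\cite{FH}
showed that finite thick generalized polygons exist for only a few girths. A
thick generalized quadrangle or octagon of order $(s,t)$ has $t\leq s^2$, by
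Higman~\cite{Higman}, and a thick generalized hexagon has $t\leq s^3$, by
Haemers and Roos~\cite{HR}. These theorems only exclude equality in the exact
form of the Moore bound. Ihringer~\cite{Ihr} obtained related restrictions for
graphs that are assumed to be close to strongly regular. For $k=5$, Conlon, Fox,
Sudakov, and Zhao~\cite{CFSZ} used sparse regularity to show that
\eqref{eq:moore} can be improved by an unbounded factor when the vertices of $Y$
have a fixed degree at least three and $d_X\to\infty$. Very recently,
Garbe~\cite{Garbe} used eigenvalues to improve the ordinary Moore bound for
girths seven and eleven, where its order of magnitude is known to be correct.

In this paper we lower the exponent. To our knowledge, this is the first such
improvement for any girth and any range of part sizes. For odd
$k=2\ell+1\geq5$, put
$$
    (\alpha,\delta)=
    \begin{cases}
        (16,\ 1/32) & \text{if $\ell$ is even},\\
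        (40,\ 1/84) & \text{if $\ell$ is odd},
    \end{cases}
    \qquad
    \gamma=\frac{(\ell+1)\alpha+\ell}{\ell\alpha+\ell+1}.
$$
Note that $1<\gamma<\frac{k+1}{k-1}$.

\begin{theorem}\label{thm:main}
For every odd $k=2\ell+1\geq5$ there are constants $c_k,c'_k>0$ with the
following properties.
\begin{itemize}
\item[$(a)$] If a bipartite graph of girth greater than $2k$ has parts $X$ and
$Y$ with average degrees $d_Y\geq4$ and $d_X\geq d_Y^{\,\alpha}$, then
$$
    |X|\geq c_k\,d_X^{\,\ell}\,d_Y^{\,\ell+1+\delta}.
$$
\item[$(b)$] If $m^{\gamma}\leq n\leq m^{(k+1)/(k-1)}$, then
$$
    \ex(m,n,\cC_{2k})\leq c'_k\,(mn)^{\frac{k+1}{2k}}
    \left(\frac{n^{k-1}}{m^{k+1}}\right)^{\frac{\delta}{2k(k+\delta)}}.
$$
\end{itemize}
\end{theorem}

Part (b) saves a power of $m$ for every fixed value of $\log n/\log m$ in
$[\gamma,\frac{k+1}{k-1})$. The case $k=5$ is displayed in the abstract. No
regularity is assumed, and we have not tried to optimize $\alpha$ and $\delta$.

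For the hexagon the same ideas give a constant factor, over a range of degrees
that is best possible.

\begin{theorem}\label{thm:hex}
Let $s,t\geq1$, and let $G$ be a $\{C_4,C_6\}$-free bipartite graph with
nonempty parts $X$ and $Y$. If all vertices of $X$ have degree $t$ and all
vertices of $Y$ have degree $s+1$, then
$$
    |X|\geq2s^2t-10s^4.
$$
\end{theorem}

When $s\to\infty$ and $t/s^2\to\infty$, this is $2-o(1)$ times the Moore bound.
The exponent in the condition $t/s^2\to\infty$ cannot be lowered, because
generalized quadrangles attain the Moore bound with $t=s^2+1$.

\section{Preliminaries}
\label{sec:preliminaries}

Until the end of Section~\ref{sec:proof}, $k=2\ell+1\geq5$ is fixed. We write
$f\lesssim g$ if $f\leq Cg$ for a constant $C$ that depends only on $k$. Between
matrices, $\leq$ and $\lesssim$ are meant entry by entry, while $M\preceq M'$
means that $M'-M$ is positive semidefinite. The identity and all-ones matrices
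are $I$ and $J$. The entrywise product is $M\circ M'$, and $M^{\circ j}$ is the
$j$th entrywise power. If $M$ is symmetric with eigenvalues $\theta_i$, then
$\|M\|_u=(\sum_i|\theta_i|^u)^{1/u}$. Apart from \eqref{eq:NV}, we quote only the
following standard facts.

\begin{lemma}[see \cite{Bhatia,HJ}]\label{lem:standard}
Let $M$ and $M'$ be real symmetric matrices of the same order.
\begin{itemize}
\item[$(a)$] If $M,M'\succeq0$, then $M\circ M'\succeq0$ and $\tr(MM')\geq0$.
\item[$(b)$] If $0\preceq M\preceq M'$, then $\tr M^4\leq\tr (M')^4$.
\item[$(c)$] If $u>1$ and $1/u+1/u'=1$, then
$|\tr(MM')|\leq\|M\|_u\|M'\|_{u'}$.
\end{itemize}
\end{lemma}

Let $1\leq s\leq t$ be integers. An \emph{$(s,t)$-system} is a bipartite graph
of girth greater than $2k$, with vertex classes called \emph{points} and
\emph{lines}, in which every line has degree exactly $s+1$, every point has
degree at most $t$, and the average degree of the points is at least $t/8$.
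Theorem~\ref{thm:main} will be reduced to such systems by splitting vertices.

Consider an $(s,t)$-system with $N$ points. Its \emph{point graph} joins two
distinct points if they lie on a common line, which is then unique. Let $A$ be
the adjacency matrix of the point graph, and put
$$
    \Delta=st,\qquad W=\frac{A}{\Delta},\qquad
    K=\frac{N}{\Delta^{\ell}},\qquad L=\frac{K}{s}.
$$
Every power of $W$ is symmetric and nonnegative, with row sums at most one. In
this notation the Moore bound says that $L\gtrsim1$. Our aim is to prove that
$L\gtrsim s^{\delta}$ when $t\geq s^{\alpha}$.

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

The point graph has few closed walks of length $k$, so $W$ has many negative
eigenvalues. If $L$ is small, then many of them have size roughly $1/s$. We take
a multiple $R$ of the projection onto the corresponding eigenvectors, and we
estimate the spectrum of $R\circ R$ from both sides. A general matrix inequality
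shows that the estimates are incompatible unless $L$ is at least a power of $s$.

Entrywise products of spectral projections are classical, as they give the Krein
conditions for strongly regular graphs. They have been applied to graphs without
exact structure by Ihringer~\cite{Ihr} and by Jin, Milojevi\'c, Tomon, and
Zhang~\cite{JMTZ}, among others. The idea that a large spectrum with small
higher moments must be structured was suggested by the work of Bateman and
Katz~\cite{BK} on cap sets.

The girth is used only through the first lemma.

\begin{lemma}\label{lem:walks}
Every $(s,t)$-system satisfies the following.
\begin{itemize}
\item[$(a)$] All eigenvalues of $W$ are at least $-1/s$, and the largest is at
least $1/8$.
\item[$(b)$] $(W^r)_{xx}\lesssim\Delta^{-r/2}$ for every point $x$ and every
even $r\leq2\ell$. In particular, $\tr W^{2\ell}\lesssim K$. Moreover,
$\tr W^k\lesssim K/t$.
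\item[$(c)$] For $h\in\{\ell,\ell+1\}$,
$$
    W^h\lesssim\Delta^{-\ell}s^{\ell-h}J+\sum_{i=0}^{h-1}\Delta^{-(h-i)/2}W^i.
$$
\item[$(d)$] $W^r\lesssim\Delta^{-\ell}(I+J/s)$ for $2\ell\leq r\leq3\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
If $B$ is the point--line incidence matrix, then $BB^{\mathsf T}-A$ is diagonal
with entries at most $t$. Hence $A\succeq-tI$. The average row sum of $A$ is at
least $\Delta/8$. This proves (a).

Call a walk in the point graph \emph{reduced} if consecutive steps use different
lines. Let $(A_i)_{xy}$ count the reduced walks of length $i$ from $x$ to $y$,
with $A_0=I$ and $A_{-1}=0$. These correspond to the non-backtracking walks of
length $2i$ from $x$ to $y$ in the bipartite graph. Any $2k$ edges of that graph
form a forest. So no non-backtracking walk of positive length at most $2k$ is
closed, and a non-backtracking walk of length at most $k$ is determined by its
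ends. In particular, a reduced walk of length $\ell+1$ from $x$ to $y$ is
determined by its last line. Therefore
\begin{equation}\label{eq:girth}
    (A_i)_{xx}=0\quad(1\leq i\leq k),\qquad
    A_i\leq J\quad(i\leq\ell),\qquad
    A_{\ell+1}\leq tJ.
\end{equation}
For $i>\ell$ it follows that
$A_i\leq A^{i-\ell-1}A_{\ell+1}\leq\Delta^{i-\ell}J/s$.

Extend a reduced walk $x_0\ldots x_i$, where $i\geq1$, by one step to a point
$y$. If the step uses a different line from the preceding one, the new walk is
reduced. If it uses the same line and $y\neq x_{i-1}$, then
$x_0\ldots x_{i-1}y$ is reduced, and it arises from at most $s$ choices of
$x_i$. If $y=x_{i-1}$, then $x_0\ldots x_{i-1}$ arises from at most $\Delta$
choices of $x_i$. Thus
$$
    A_iA\leq A_{i+1}+sA_i+\Delta A_{i-1},
$$
and this also holds for $i=0$. Put $w_j=\Delta^{j/2}$ for even $j$, and
$w_j=s\Delta^{(j-1)/2}$ for odd $j$. Since $s^2\leq\Delta$, we have
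$sw_j\leq w_{j+1}$, $\Delta w_j=w_{j+2}$ and $w_j\leq\Delta^{j/2}$. Induction on
$r$ gives
\begin{equation}\label{eq:expand}
    A^r\leq3^r\sum_{i=0}^{r}w_{r-i}A_i,
    \qquad\text{and hence}\qquad
    W^r\leq3^r\sum_{i=0}^{r}\Delta^{-(r+i)/2}A_i.
\end{equation}

By \eqref{eq:girth} and \eqref{eq:expand}, $(A^r)_{xx}\leq3^rw_r$ for $r\leq k$.
This gives (b), as $Nw_k/\Delta^k=K/t$. For (c), use \eqref{eq:girth} for the
term $i=h$ of \eqref{eq:expand}, and use $A_i\leq\Delta^iW^i$ for the other
terms. For (d), the term $i=0$ of the last sum is at most $\Delta^{-\ell}I$. A
term with $1\leq i\leq\ell$ is at most
$\Delta^{-\ell-1/2}J\leq\Delta^{-\ell}J/s$, and a term with $\ell<i\leq r$ is at
most $\Delta^{-i}A_i\leq\Delta^{-\ell}J/s$.
\qed
\end{proof}

The bound on $\tr W^{2\ell}$ limits the correlation between a small power of $W$
and a positive semidefinite matrix whose eigenvalues are small.

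\begin{lemma}\label{lem:holder}
Let $M\succeq0$ be an $N\times N$ matrix with $\tr M\leq1$. If $r,j\geq1$ are
integers with $(j+1)r\leq2\ell$, then
$$
    |\tr(W^rM)|\lesssim\Bigl(K\bigl(\tr M^{1+1/j}\bigr)^{j}\Bigr)^{r/(2\ell)}.
$$
\end{lemma}

\begin{proof}
Put $u=2\ell/r$ and $u'=u/(u-1)$. By Lemma~\ref{lem:walks}(b),
$\|W^r\|_u\lesssim K^{1/u}$. The eigenvalues $\sigma_i$ of $M$ are nonnegative
and have sum at most one. Since $u-1\geq j$, H\"older's inequality with weights
$\sigma_i$ gives
$$
    \|M\|_{u'}^{u}
    =\Bigl(\sum_i\sigma_i\,\sigma_i^{1/(u-1)}\Bigr)^{u-1}
    \leq\Bigl(\sum_i\sigma_i\,\sigma_i^{1/j}\Bigr)^{j}.
$$
Now apply Lemma~\ref{lem:standard}(c).
\qed
\end{proof}

Next comes the matrix inequality. Let $R\succeq0$ be any $N\times N$ matrix with
diagonal entries at most one. For $j\geq1$ define
$$
    M_j=\frac1N R^{\circ j},\qquad E_j=\frac1{N^2}\sum_{x,y}R_{xy}^{\,j}.
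$$
Then $M_j\succeq0$, $\tr M_j\leq1$ and $\tr M_j^2=E_{2j}$.

\begin{lemma}\label{lem:key}
For every such matrix $R$,
$$
    \bigl(\tr M_2^{3/2}\bigr)^{8}\leq E_8\,\tr M_2^4.
$$
\end{lemma}

\begin{proof}
Write $R_{xy}=\langle v_x,v_y\rangle$, where the vectors $v_x$ have length at
most one. Let $M=R\circ R$, and let $Q=M^{1/2}$ be its positive semidefinite
square root. For each $x$ define the symmetric matrix
$$
    T_x=\sum_yQ_{xy}\,v_yv_y^{\mathsf T}.
$$
Then $\sum_xv_x^{\mathsf T}T_xv_x=\sum_{x,y}Q_{xy}M_{xy}=\tr M^{3/2}$. Since
$|v_x^{\mathsf T}T_xv_x|^4\leq\tr T_x^4$, we get
$$
    \bigl(\tr M^{3/2}\bigr)^4\leq N^3\sum_x\tr T_x^4
    =N^3\sum_{\mathbf y}f(\mathbf y)g(\mathbf y).
$$
Here $\mathbf y=(y_1,y_2,y_3,y_4)$ runs over all quadruples of indices, and
$$
    f(\mathbf y)=\sum_xQ_{xy_1}Q_{xy_2}Q_{xy_3}Q_{xy_4},\qquad
    g(\mathbf y)=R_{y_1y_2}R_{y_2y_3}R_{y_3y_4}R_{y_4y_1}.
$$
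As $Q^2=M$, we have
$\sum_{\mathbf y}f(\mathbf y)^2=\sum_{x,x'}(M_{xx'})^4=N^2E_8$. Also
$\sum_{\mathbf y}g(\mathbf y)^2=\tr M^4$. By the Cauchy--Schwarz inequality,
$(\tr M^{3/2})^8\leq N^8E_8\tr M^4$. Dividing by $N^{12}$ gives the result.
\qed
\end{proof}

We now choose $R$ and estimate the three quantities in Lemma~\ref{lem:key}. In
Lemmas~\ref{lem:R}--\ref{lem:lower} we work with an $(s,t)$-system satisfying
\begin{equation}\label{eq:standing}
    t\geq s^{\alpha},\qquad L\leq s^{\delta},\qquad s\geq s_0,
\end{equation}
where $s_0$ is sufficiently large in terms of $k$.

\begin{lemma}\label{lem:R}
There are a number $\lambda$ with $1/K\lesssim\lambda\leq1/s$ and a matrix
$R\succeq0$ with diagonal entries at most one such that
\begin{itemize}
\item[$(a)$] $R\preceq\lambda^{2\ell-r}\Delta^{\ell}W^r$ for every even
$r\geq0$;
\item[$(b)$] $|\tr(W^rR)|\gtrsim N\lambda^r/L$ for every integer $r\geq0$.
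\end{itemize}
\end{lemma}

\begin{proof}
For $\lambda>0$, let $D(\lambda)$ be the number of eigenvalues $\theta$ of $W$
with $\theta\leq-\lambda$. Since $k$ is odd, Lemma~\ref{lem:walks}(a),(b) and
\eqref{eq:standing} give
$$
    \int_0^{1/s}k\lambda^{2\ell}D(\lambda)\,d\lambda
    =\sum_{\theta<0}|\theta|^k\geq8^{-k}-\tr W^k\geq\tfrac12\,8^{-k}.
$$
The integrand is at most $k\tr W^{2\ell}\lesssim K$. Hence, for a small constant
$c>0$ depending on $k$, the range $\lambda\leq c/K$ contributes at most
$\frac14 8^{-k}$. So there is $\lambda\in[c/K,1/s]$ with
$\lambda^{2\ell}D(\lambda)\gtrsim s$.

Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors with
eigenvalue at most $-\lambda$. Then $\Pi\preceq\lambda^{-r}W^r$ for even $r$.
Taking $r=2\ell$ and using Lemma~\ref{lem:walks}(b), we obtain
$\Pi_{xx}\lesssim\lambda^{-2\ell}\Delta^{-\ell}$. Thus
$$
    R=c'\lambda^{2\ell}\Delta^{\ell}\,\Pi
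$$
has diagonal entries at most one, for a suitable $c'\in(0,1]$ depending on $k$,
and it satisfies (a). The selected eigenvalues all have the same sign, so
$$
    |\tr(W^rR)|\geq c'\lambda^{2\ell+r}\Delta^{\ell}D(\lambda)
    \gtrsim s\Delta^{\ell}\lambda^r=N\lambda^r/L.
$$
This proves (b).
\qed
\end{proof}

Fix these $\lambda$ and $R$. The bounds on $\lambda$ imply that $L\gtrsim1$. Put
$p=\alpha/2$, so that $p=8$ for even $\ell$ and $p=20$ for odd $\ell$. In both
cases $2p\delta\leq1/2$. Hence
$\lambda^{-2p}\lesssim K^{2p}\leq s^{2p+1/2}$, whereas $\Delta\geq s^{2p+1}$. As
$s\geq s_0$, it follows that
\begin{equation}\label{eq:Delta}
    \Delta^{-1/2}\leq\lambda^{p}.
\end{equation}
Let $h$ be the even member of $\{\ell,\ell+1\}$, and let $b=2\ell-h$. Then $b$
is even and $2\leq b\leq\ell$. Since $\ell\geq2$, we also have
\begin{equation}\label{eq:hb}
    3b\geq2\ell\qquad\text{and}\qquad 3h\leq4\ell.
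\end{equation}
Finally, put
$$
    \mu_r(j)=\tr(W^rM_j)=\frac1N\sum_{x,y}(W^r)_{xy}R_{xy}^{\,j},
    \qquad
    Z=\begin{cases}
        1 & \text{if $\ell$ is even},\\
        s^{1/3}L^{20/3} & \text{if $\ell$ is odd}.
    \end{cases}
$$
The weights $(W^r)_{xy}/N$ are nonnegative and have sum at most one, and
$Z\gtrsim1$.

\begin{lemma}\label{lem:moment}
We have $E_8\lesssim Z\lambda^{8\ell}/K$.
\end{lemma}

\begin{proof}
Let $z=\mu_h(p)$, which is nonnegative since $p$ is even. By
Lemma~\ref{lem:R}(a) with $r=h$, Lemma~\ref{lem:standard}(a), and H\"older's
inequality,
\begin{equation}\label{eq:Ep}
    E_p=\frac1N\tr(RM_{p-1})\leq\frac{\lambda^{b}}{K}\,\mu_h(p-1)
    \leq\frac{\lambda^{b}}{K}\,z^{1-1/p}.
\end{equation}

Take an orthonormal eigenbasis $(\varphi_\nu)$ of $W$, with eigenvalues
$\theta_\nu$. Then
$\mu_i(p)=\sum_\nu\theta_\nu^i\,\varphi_\nu^{\mathsf T}M_p\varphi_\nu$, and the
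numbers $\varphi_\nu^{\mathsf T}M_p\varphi_\nu$ are nonnegative with sum at most
one. Since $h$ is even, $\mu_i(p)\leq z^{i/h}$ for $0\leq i<h$. Now multiply the
$(x,y)$ entry of Lemma~\ref{lem:walks}(c) by $R_{xy}^{\,p}/N\geq0$ and sum over
$x$ and $y$. With $\beta=s^{\ell-h}\lambda^b$, this and \eqref{eq:Ep} give
\begin{align*}
    z&\lesssim Ks^{\ell-h}E_p+\sum_{i=0}^{h-1}\Delta^{-(h-i)/2}\mu_i(p)\\
     &\leq\beta z^{1-1/p}+\sum_{i=0}^{h-1}\Delta^{-(h-i)/2}z^{i/h}.
\end{align*}
One of the $h+1$ terms on the last line is $\gtrsim z$. Hence $z\lesssim\beta^p$
or $z\lesssim\Delta^{-h/2}$. We have $\beta\geq\lambda^{\ell}$, because
$s\lambda\leq1$. So $\Delta^{-h/2}\leq\lambda^{p\ell}\leq\beta^p$ by
\eqref{eq:Delta}, and $z\lesssim\beta^p$ in either case. Returning to
\eqref{eq:Ep}, we find that
$$
    E_p\lesssim s^{h-\ell}\beta^p/K.
$$

If $\ell$ is even, then $h=\ell$, $\beta=\lambda^{\ell}$ and $p=8$, and we are
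done. If $\ell$ is odd, then
$\beta=\lambda^{\ell}/(s\lambda)\lesssim L\lambda^{\ell}$, so
$E_{20}\lesssim sL^{20}\lambda^{20\ell}/K$. Lemma~\ref{lem:R}(a) with $r=0$
gives $E_2=\tr(RM_1)/N\leq\lambda^{2\ell}/K$. The result follows from H\"older's
inequality $E_8\leq E_2^{2/3}E_{20}^{1/3}$.
\qed
\end{proof}

The next estimate supplies the factor $s$ that we gain.

\begin{lemma}\label{lem:upper}
We have $\tr M_2^4\lesssim LZ^{1/2}\lambda^{8\ell}/K^4$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:R}(a) with $r=b$ and Lemma~\ref{lem:standard}(a),
$$
    0\preceq M_2\preceq\frac{\lambda^h}{K}\,(R\circ W^b).
$$
Lemma~\ref{lem:standard}(b) therefore gives
\begin{equation}\label{eq:dominate}
    \tr M_2^4\leq\frac{\lambda^{4h}}{K^4}\,\tr\bigl((R\circ W^b)^4\bigr).
\end{equation}
Expand the last trace as a sum over quadruples of points. In each term, bound
the product of the four entries of $R$ by the average of their fourth powers.
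By cyclic symmetry and the nonnegativity of $W$,
$$
    \tr\bigl((R\circ W^b)^4\bigr)
    \leq\sum_{x,y}R_{xy}^{\,4}(W^b)_{xy}(W^{3b})_{xy}.
$$
By \eqref{eq:hb}, Lemma~\ref{lem:walks}(d) applies with $r=3b$. Together with
Lemma~\ref{lem:walks}(b), it shows that the right side is
$$
    \lesssim\Delta^{-\ell}\tr W^b+L\mu_b(4)\lesssim K\Delta^{-b/2}+L\mu_b(4).
$$
By \eqref{eq:Delta} and $s\leq1/\lambda$, we have
$K\Delta^{-b/2}\leq L\lambda^{8b-1}\leq L\lambda^{4b}$. Lemma~\ref{lem:holder}
with $M=M_4$, $r=b$ and $j=1$, followed by Lemma~\ref{lem:moment}, gives
$$
    \mu_b(4)\lesssim(KE_8)^{b/(2\ell)}\lesssim Z^{1/2}\lambda^{4b}.
$$
Substitute these bounds into \eqref{eq:dominate} and use $h+b=2\ell$.
\qed
\end{proof}

In the other direction, $R\circ R$ correlates with a small power of $W$, and
this forces it to have large eigenvalues.

\begin{lemma}\label{lem:lower}
We have $\bigl(\tr M_2^{3/2}\bigr)^2\gtrsim\lambda^{4\ell}/(L^8K)$.
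\end{lemma}

\begin{proof}
Let $a=h/2$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:R}(b),
$$
    \mu_a(2)\geq\mu_a(1)^2\gtrsim\lambda^{2a}/L^2.
$$
By \eqref{eq:hb} we have $3a\leq2\ell$. So Lemma~\ref{lem:holder} applies with
$M=M_2$, $r=a$ and $j=2$, and it gives
$$
    K\bigl(\tr M_2^{3/2}\bigr)^2\gtrsim\mu_a(2)^{2\ell/a}
    \gtrsim\lambda^{4\ell}L^{-4\ell/a}.
$$
The lemma follows, since $4\ell/a\leq8$ and $L\gtrsim1$.
\qed
\end{proof}

Combining the three estimates settles the case of $(s,t)$-systems.

\begin{lemma}\label{lem:system}
Every $(s,t)$-system with $t\geq s^{\alpha}$ has
$N\gtrsim s^{\ell+1+\delta}t^{\ell}$ points.
\end{lemma}

\begin{proof}
We must show that $L\gtrsim s^{\delta}$. Lemma~\ref{lem:walks}(a),(b) gives
$8^{-2\ell}\leq\tr W^{2\ell}\lesssim K$, which is enough when $s<s_0$. There is
nothing to prove if $L>s^{\delta}$. So we may assume \eqref{eq:standing}.
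Inserting Lemmas~\ref{lem:moment}, \ref{lem:upper} and~\ref{lem:lower} into
Lemma~\ref{lem:key}, we obtain
$$
    \frac{\lambda^{16\ell}}{L^{32}K^4}\lesssim
    \frac{Z\lambda^{8\ell}}{K}\cdot\frac{LZ^{1/2}\lambda^{8\ell}}{K^4}.
$$
Since $K=Ls$, this says that $s\lesssim L^{32}Z^{3/2}$. For even $\ell$ we get
$L\gtrsim s^{1/32}$. For odd $\ell$ we get $s\lesssim s^{1/2}L^{42}$, and so
$L\gtrsim s^{1/84}$.
\qed
\end{proof}

\medskip
\noindent\textit{Proof of Theorem~\ref{thm:main}. }
For (a), let $e$ be the number of edges, and put
$$
    s=\lfloor d_Y/2\rfloor-1,\qquad t=\lceil d_X\rceil.
$$
Then $s\geq\max\{1,d_Y/6\}$ and $s^{\alpha}\leq t\leq2d_X$. At each vertex of
$Y$, discard at most $s$ edges and divide the rest into groups of size $s+1$.
Replace the vertex by one new vertex for each group. At most $s|Y|\leq e/2$
edges are lost. Next, replace each vertex of $X$, of current degree $d$, by
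$\lceil d/t\rceil$ vertices of degree at most $t$ that share out its edges. This
produces $N\leq|X|+e/t\leq2|X|$ points, of average degree at least
$d_X/4\geq t/8$.

A cycle of the new graph gives a closed trail of the same length in the old one,
so the girth has not decreased. We therefore have an $(s,t)$-system, and
Lemma~\ref{lem:system} yields
$$
    |X|\geq N/2\gtrsim s^{\ell+1+\delta}t^{\ell}
    \gtrsim d_X^{\,\ell}\,d_Y^{\,\ell+1+\delta}.
$$

For (b), define $S$ by $nS=(mn)^{(k+1)/(2k)}$, that is,
$S^k=m^{\ell+1}/n^{\ell}$. The two assumptions on $n$ are equivalent to
$n/m\geq S^{\alpha-1}$ and $S\geq1$. Let $G$ be a $\cC_{2k}$-free bipartite
graph with $|X|=m$, $|Y|=n$ and $e$ edges. The desired bound is equivalent to
$e\lesssim nS^{k/(k+\delta)}$.

By \eqref{eq:NV}, $e\leq6knS$. Keep any $\lfloor e/(6k)\rfloor$ edges of $G$.
The resulting graph has $d_Y\leq S$, and hence
$d_X=d_Y\,n/m\geq d_Y^{\,\alpha}$. If $d_Y<4$, then $e\lesssim n$ and we are
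done. Otherwise (a) gives $m\gtrsim(n/m)^{\ell}d_Y^{\,k+\delta}$, that is,
$d_Y^{\,k+\delta}\lesssim S^k$. Therefore
$e\lesssim nd_Y\lesssim nS^{k/(k+\delta)}$.
\qed

\section{Proof of Theorem \ref{thm:hex}}
\label{sec:hex}

The following argument is a robust form of the Krein condition that yields
Higman's inequality for generalized quadrangles. Put
$$
    m=|X|,\qquad \Delta=st,\qquad L=\frac{m}{s^2t},\qquad
    \varepsilon=\frac{s^2}{t}.
$$
We must show that $L\geq2-10\varepsilon$. This is trivial if $t<s$. If
$t\geq s$, then counting the vertices at distance one or three from a vertex of
$Y$ gives $m\geq(s+1)(s(t-1)+1)\geq s^2t$. So we may assume that $1\leq L\leq2$
and $\varepsilon\leq1/10$.

Regard $X$ as the set of points and $Y$ as the set of lines. The point graph is
$\Delta$-regular, and its adjacency matrix satisfies $A\succeq-tI$ as before.
Since $G$ is $\{C_4,C_6\}$-free, a point has at most one neighbour on any line
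that does not contain it. Thus adjacent points have exactly $s-1$ common
neighbours, and distinct nonadjacent points have at most $t$. The matrix
$P=A^2-(\Delta^2/m)J$ is positive semidefinite, and $\Delta^2/m=t/L$. Hence
\begin{equation}\label{eq:P}
    P\leq t\Bigl(1-\frac1L\Bigr)J-(t-s)A+\Delta I.
\end{equation}

Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors of $A$
with negative eigenvalues, and let $R=A^2\Pi$. Then $0\preceq R\preceq A^2$, so
$0\leq R_{xx}\leq\Delta$. Write $T=\sum_{\theta<0}|\theta|^3=\tau\Delta^3$, the
sum being over the negative eigenvalues of $A$. Since $\tr A^3=m\Delta(s-1)$ and
$\Delta$ is an eigenvalue,
$$
    \tau\geq1-\frac{ms}{\Delta^2}=1-\frac{Ls}{t}\geq1-2\varepsilon.
$$
We have $\sum_{x,y}R_{xy}^{\,2}=\sum_{\theta<0}\theta^4\leq tT$. Moreover
$\sum_{x,y}A_{xy}R_{xy}=-T$, so the Cauchy--Schwarz inequality gives
$\sum_{x,y}A_{xy}R_{xy}^{\,2}\geq T^2/(m\Delta)$. By
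Lemma~\ref{lem:standard}(a) and \eqref{eq:P},
$$
    0\leq\sum_{x,y}P_{xy}R_{xy}^{\,2}
    \leq t^2\Bigl(1-\frac1L\Bigr)T-\frac{(t-s)T^2}{m\Delta}+m\Delta^3.
$$
Multiplying by $L/(t^2T)$ and rearranging, we conclude that
$$
    L\geq1+\Bigl(1-\frac st\Bigr)\tau-\frac{L^2\varepsilon}{\tau}
    \geq1+(1-\varepsilon)(1-2\varepsilon)-5\varepsilon\geq2-8\varepsilon.
$$
This proves Theorem~\ref{thm:hex}.
\qed

\section{Conclusions}

For every odd $k\geq5$, counting paths does not give the correct exponent of
$\ex(m,n,\cC_{2k})$ when the parts are sufficiently unbalanced. By~\cite{Theo},
that exponent is attained if a bounded number of paths of length $k$ between two
vertices is allowed. So the relaxed problem and the girth problem have different
exponents.

Our proof does not apply to balanced graphs or to even $k$, and it uses the
absence of the shorter cycles as well as that of $C_{2k}$. Three questions seem
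natural. Does Theorem~\ref{thm:main}(b) remain true when only $C_{2k}$ is
forbidden? For $k=5$, generalized hexagons show that the exponent $16$ in the
condition $d_X\geq d_Y^{16}$ cannot be lowered below $3$; is there a power
saving for every exponent greater than $3$? Finally, is there a power saving for
the hexagon? The inequalities \eqref{eq:hb} fail when $\ell=1$, and for that
case we obtain only the factor of two in Theorem~\ref{thm:hex}.

\end{document}
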